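# Corner free energy of the self-dual Potts model from the open XXZ spin 1/2 chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the constant term in the free energy of the self-dual $Q$-state Potts model on a large rectangle with free boundaries, for every real $Q>4$ and every anisotropy. It is given by the infinite product conjectured by Vernier and Jacobsen in 2012, and it does not depend on the anisotropy, as predicted by Baxter. We express this term through the overlap of a dimer state with the leading eigenstate of an open XXZ chain. The boundary-bulk decomposition of Bethe states turns the overlap into the square of a determinant, which we evaluate with an exponentially small error.

## 1 Introduction

In [1], Niccoli and Terras obtained correlation functions of an open XXZ chain carrying at one end the special boundary matrix $e^{(\eta/2-\lambda)\sigma^z}$. For this matrix, a boundary Bethe state is a simple signed sum of bulk Bethe states. One can therefore compute on the bulk states, sum over the signs afterwards, and express the result by determinants. Here we apply this idea to a problem which is not considered in [1], the corner free energy of the Potts model.

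On an $M\times N$ rectangle, the partition function of a non-critical lattice model is expected to behave as
$$\log Z_{M,N}=MNf_b+Mf_s+Nf_s'+f_c+o(1).\tag{1.1}$$
The constant $f_c$ is the contribution of the four corners. It is the off-critical counterpart of the universal logarithm of Cardy and Peschel [4]. From long series expansions, Vernier and Jacobsen [2] conjectured that, for the isotropic self-dual Potts model with $\sqrt Q=q+q^{-1}>2$ and $0<q<1$,
$$e^{f_c}=\prod_{l\ge1}\frac{1}{(1-q^{8l-6})(1-q^{8l-4})^4(1-q^{8l-2})}.\tag{1.2}$$

The other terms of (1.1) are much better understood. The bulk term goes back to Baxter [5], and the surface terms were computed by Bethe ansatz in [6, 3]. In [3], Baxter also argued from inversion relations and analyticity assumptions that $f_c$ is independent of the anisotropy, but these relations do not give its value. The analogous conjecture of [2] for the square lattice Ising model was settled by free fermion methods [7]. Rigorous work on the self-dual line $Q>4$ includes the discontinuity of the transition and the correlation length [8, 9], and recently Baxter's formulas for the bulk order parameters [10]. We know of no earlier derivation of (1.2).

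We prove (1.1) and (1.2) for all $Q>4$ and all anisotropies. The difficulty is that $f_c$ is not a property of a transfer matrix eigenvalue. It is the constant term of a normalized overlap, built from determinants whose logarithms are of order $N^2$.

Several of our tools are borrowed. The Bethe states are a coordinate form of those of [11, 6], and their boundary-bulk decomposition was used in [12] before [1]. The determinant in our overlap is Tsuchiya's [13], which also governs dimer overlaps in periodic chains [14]. Factorizations into two such determinants were found by Kuperberg [15] for lattices with two reflecting sides. The norm formula is the Gaudin–Slavnov formula for open chains [16, 12], which we reprove in our normalization by interpolation in the manner of [17]. The counting function is treated as in [18], and the comparison with an elliptic determinant is inspired by [19].

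Section 2 relates the rectangle to an open chain. Section 3 constructs the Bethe states and their roots. In section 4 we compute the overlap and the norm at finite size, and we identify the leading eigenstate. Section 5 contains the thermodynamic limit and the main result, Theorem 5.1. The norm formula is proved in the appendix.

## 2 The self-dual Potts model as an open spin chain

### 2.1 Partition function and transfer matrix

Let $Q>4$ and $x>0$ be real. On the rectangle with $M$ rows and $N$ columns of vertices, set
$$Z_{M,N}=\sum_\omega(\sqrt Q\,x)^{h(\omega)}(\sqrt Q/x)^{v(\omega)}Q^{k(\omega)}.\tag{2.1}$$
Here $\omega$ is a set of open edges, with $h(\omega)$ horizontal edges, $v(\omega)$ vertical edges and $k(\omega)$ clusters. For integer $Q$, this is the Potts model with couplings $\log(1+\sqrt Q\,x^{\pm1})$. We write
$$\sqrt Q=q+q^{-1},\qquad x=\frac{q(w^2-1)}{1-q^2w^2},\qquad 0<q<1,\quad 1<w<q^{-1}.$$
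Replacing $w$ by $w^*=1/(qw)$ inverts $x$, so that
$$Z_{M,N}(w)=Z_{N,M}(w^*).\tag{2.2}$$

We use the notations $X(z)=z+z^{-1}$, $(a;p)_\infty=\prod_{l\ge0}(1-ap^l)$ and $\Delta(t)=\prod_{i<j}(t_j-t_i)$. For $\mathbf z=(z_1,\dots,z_n)$ we put $X_j=X(z_j)$ and $\Delta_{\mathbf z}=\Delta(X_1,\dots,X_n)$. Inside a product, an exponent $\pm$ means that both signs are multiplied, independently for each occurrence. The positive constants $c,C$ depend only on $q,w$ and may change from line to line.

We equip $(\mathbb C^2)^{\otimes L}$ with the bilinear pairing for which the occupation basis is orthonormal. Let $d=q^{-1/2}|10\rangle+q^{1/2}|01\rangle$, and let $e_l=|d\rangle\langle d|$ act on the sites $l,l+1$. These are Temperley–Lieb generators with loop weight $\sqrt Q$. Their sum is, up to signs and normalization, the XXZ Hamiltonian with the special boundary matrix of [1] at both ends. Define the symmetric matrices
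$$\check R_l(a,b)=1+\frac{q(a-b)}{b-q^2a}\,e_l,\qquad \check R_l(a^{-1},b^{-1})=\check R_l(a,b)^{-1}.$$
For $L=2N$, set $D=d^{\otimes N}$ and
$$T_o=\prod_{k=1}^N(1+xe_{2k-1}),\qquad T_e=\prod_{k=1}^{N-1}(1+xe_{2k}),\qquad T=T_eT_o .$$
Note that $1+xe_l=\check R_l(w,w^{-1})$.

By Euler's relation, $\omega$ has $2k+h+v-MN$ loops on the medial lattice. This gives the usual representation [20, Ch. 12]
$$Z_{M,N}=Q^{MN/2}x^{-N(M-1)}\,\langle D,\;T_e(T_oT_e)^{M-1}D\rangle.\tag{2.3}$$

### 2.2 Reduction to the leading eigenstate

On the $N$-particle sector, $T$ is a primitive non-negative matrix. Let $\Lambda$ be its Perron eigenvalue and $\Psi$ a corresponding eigenvector.

We need two known facts on random-cluster measures. Free measures with $Q\ge1$ increase with the edge weights [21, Ch. 3]. Moreover, for $Q>4$ and the weights (2.1), the free infinite-volume measure $\mathbb P^0$ connects a given vertex to distance $R$ with probability at most $Ce^{-cR}$. This is proved in [8] for $x=1$ and in [9] for all $x$.

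**Proposition 2.1.** *Uniformly in $M,N\ge1$,*
$$\log Z_{M,N}=M\log\big(Q^{N/2}x^{-N}\Lambda\big)+\log\frac{x^N\langle D,\Psi\rangle^2}{\langle T_o\Psi,\Psi\rangle}+O(Ne^{-cM}).\tag{2.4}$$

*Proof.* The vector $T_o\Psi$ is the Perron vector of the transpose of $T$, and $T_oD=(1+x\sqrt Q)^ND$. Hence (2.3) gives (2.4) with an error tending to zero as $M\to\infty$ at fixed $N$.

To obtain the rate, add a row on top of the rectangle and multiply the weights of the $2N-1$ new edges by $t\in[0,1]$. If $\mathbb P_{M,t}$ is the resulting free measure, then
$$\delta_M:=\log\frac{Z_{M+1,N}}{Z_{M,N}}=N\log Q+\sum_{e\text{ new}}\int_0^1\mathbb P_{M,t}(e\text{ open})\,\frac{dt}t .$$
Pass from $M$ to $M'>M$ by adding rows at the bottom. Condition $\mathbb P_{M',t}$ on the union of the clusters of these extra rows. The rest of the configuration follows the free measure on a subgraph of the smaller rectangle, which is dominated by $\mathbb P_{M,t}$. Therefore
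$$0\le\mathbb P_{M',t}(e\text{ open})-\mathbb P_{M,t}(e\text{ open})\le\mathbb P^0(e\text{ is connected to distance }M)\le Ce^{-cM}.$$
The same difference is also at most $Ct$. Integrating, we get $|\delta_{M'}-\delta_M|\le CNe^{-cM}$. Letting $M'\to\infty$ and summing over $M$ gives the stated error. ∎

## 3 Transfer matrix spectrum and eigenstates

### 3.1 Boundary Bethe states

Consider $n$ particles on $L$ sites with inhomogeneities $\mathbf w=(w_1,\dots,w_L)$. Put
$$\varphi_l(z)=\frac1{zw_l-q}\prod_{k<l}\frac{1-qzw_k}{zw_k-q},\qquad \tau(z|\mathbf w)=\prod_{k=1}^L\frac{1-qzw_k}{zw_k-q},$$
$$S(y,z)=\frac{z-q^2y}{z-y}\cdot\frac{yz-q^2}{yz-1}=q^2\,\frac{X(z/q^2)-X(y)}{X(z)-X(y)}.\tag{3.1}$$
The component of the Bethe state with particles at $l_1<\dots<l_n$ is
$$\Psi_{l_1\dots l_n}(\mathbf z|\mathbf w)=\sum_{\tilde{\mathbf z}}\ \prod_{j=1}^n\frac{\varphi_{l_j}(\tilde z_j)}{\tilde z_j-\tilde z_j^{-1}}\prod_{i<j}S(\tilde z_i,\tilde z_j).\tag{3.2}$$
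The sum runs over the $2^nn!$ tuples obtained by permuting and inverting the $z_j$.

Formula (3.2) is the boundary-bulk decomposition. The sum over permutations, with the first factor of (3.1), is a bulk Bethe state. The second factor is the two-body coefficient of the sum over signs in [12, 1].

The Bethe equations are
$$\kappa_j(z_j)=\kappa_j(z_j^{-1}),\qquad \kappa_j(z)=\tau(z|\mathbf w)\prod_{i\ne j}S(z_i,z),\qquad 1\le j\le n.\tag{3.3}$$
They are unchanged if the $w_k$ are permuted or inverted. A solution is *admissible* if the $X_j$ are distinct, $z_j^2\ne1$, and all the factors in (3.3) are finite and non-zero.

Let $\mathbf w_\circ=(w,w^{-1},\dots,w,w^{-1})$, with $L=2N$.

**Proposition 3.1.** *For any $\mathbf z$,*
$$\check R_l(w_l,w_{l+1})\,\Psi(\mathbf z|\dots w_l,w_{l+1}\dots)=\Psi(\mathbf z|\dots w_{l+1},w_l\dots).\tag{3.4}$$
*If $\mathbf z$ is an admissible solution for $\mathbf w_\circ$ with $n=N$, then $\Psi=\Psi(\mathbf z|\mathbf w_\circ)$ satisfies $T_o\Psi=\Psi(\mathbf z|\mathbf w_\circ^{-1})$ and*
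$$T\Psi=\Lambda_{\mathbf z}\Psi,\qquad\Lambda_{\mathbf z}=\prod_{j=1}^N\frac{X(w/q)-X_j}{X(qw)-X_j}.\tag{3.5}$$

*Proof.* Write $a=w_l$ and $b=w_{l+1}$. If the two sites are empty, the component is symmetric in $a,b$.

If they carry one particle with parameter $z$, its two amplitudes are $(zb-q,\,1-qza)$ up to a symmetric factor. The part of this vector orthogonal to $d$ is symmetric in $a,b$. Its pairing with $d$ is $q^{-1/2}z(b-q^2a)$, and $\check R_l$ multiplies $d$ by $(a-q^2b)/(b-q^2a)$, as required.

If they carry two particles with parameters $y,z$, the part antisymmetric in $a,b$ is proportional to $S(y,z)(y-q^2z)$. It cancels when $y$ and $z$ are exchanged. This proves (3.4).

Next, $\prod_j\big(X(w_1/q)-X_j\big)\,\Psi$ is invariant under $w_1\to w_1^{-1}$. Indeed,
$$q\big(X(w_1/q)-X(z)\big)=z^{-1}(zw_1-q)(1-qz/w_1).$$
Multiplied by $\varphi_l(z)$ with $l\ge2$, this is invariant. Multiplied by $\varphi_1(z)$, it gives $z^{-1}-q/w_1$. The last term cancels between $\tilde z_1$ and $\tilde z_1^{-1}$, because $S(y,z)$ depends on $y$ only through $X(y)$.

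Finally, inverting $w_L$ affects only $\varphi_L(z)$, which decreases by
$$\tau(z|\mathbf w)\,\frac{1-w_L^2}{(1-qzw_L)(1-qw_L/z)} .$$
By (3.3), this contribution cancels between $\tilde z_n$ and $\tilde z_n^{-1}$.

By (3.4), $T_o$ turns $\mathbf w_\circ$ into $\mathbf w_\circ^{-1}$, and $T_e$ turns the latter into $\mathbf w_\circ$ with its first and last entries inverted. The two reflection properties give (3.5). ∎

### 3.2 The Bethe roots

From now on $n=N$ and $\mathbf w=\mathbf w_\circ$. Put
$$\phi(z)=(1-wz)(1-z/w),\qquad W_m=w^m+w^{-m},\qquad\chi_m=1+(-1)^m,\qquad p_m=\sum_j(z_j^m+z_j^{-m}).$$
Substitution in (3.3) gives $\kappa_j(z_j^{-1})/\kappa_j(z_j)=\mathfrak a(z_j)$ identically in $\mathbf z$, where
$$\mathfrak a(z)=z^{2N+2}\frac{Y(z)}{Y(1/z)},\qquad Y(z)=\frac{\prod_j(1-q^2zz_j^{\pm1})}{(1-q^2z^2)\,\phi(qz)^{2N}}=\exp\sum_{m\ge1}\frac{y_m}mz^m,$$
$$y_m=2Nq^mW_m+q^m\chi_m-q^{2m}p_m.\tag{3.6}$$
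The counting function is
$$\Xi(\theta)=(2N+2)\theta+2\sum_{m\ge1}\frac{y_m}m\sin m\theta,\qquad \mathfrak a(e^{i\theta})=e^{i\Xi(\theta)}.$$
We also set $P(z)=(1-z^2)\prod_j(1-zz_j^{\pm1})$ and
$$A_m=\frac{2q^mW_m}{1+q^{2m}},\qquad B_m=-\chi_m\,\frac{1-q^m}{1+q^{2m}}.\tag{3.7}$$

**Proposition 3.2.** *Fix $0<q_0<1$, $w_0>1$ and $r$ with $q_0w_0<r<1$, and let $\rho=\sqrt r$. For large $N$, the equations $\mathfrak a(z_j)=1$ have a solution $z_j=e^{i\theta_j}$ with $0<\theta_1<\dots<\theta_N<\pi$, continuous in $(q,w)\in[0,q_0]\times[1,w_0]$. Uniformly in these parameters:*

1. *$p_m=NA_m+B_m+\epsilon_m$, with $|\epsilon_m|\le Cm\,r^{-m}e^{-cN}$;*
2. *$|\mathfrak a|\le Ce^{-cN}$ on $|z|=r$ and on $|z|=\rho$, and $cN\le\Xi'\le CN$;*
3. *$1-\mathfrak a=PYe^{h}$, with $|h|\le Ce^{-cN}$ on $\rho\le|z|\le\rho^{-1}$.*

*Proof.* Take a real sequence $\epsilon$ with $\|\epsilon\|:=\sup_m r^m|\epsilon_m|/m\le1$. Define $y_m$, $Y$ and $\mathfrak a$ by inserting $p_m=NA_m+B_m+\epsilon_m$ in (3.6). Then
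$$y_m=NA_m+B_m+\chi_m-q^{2m}\epsilon_m.\tag{3.8}$$
On $r\le|z|\le r^{-1}$, we thus have $\mathfrak a=\mathsf b^{2N}z^2e^{O(1)}$, where
$$\mathsf b(z)=z\exp\sum_{m\ge1}\frac{A_m}{2m}(z^m-z^{-m})=z\prod_{l\ge0}\left(\frac{\phi(q^{2l+1}/z)}{\phi(q^{2l+1}z)}\right)^{(-1)^l}.$$

For $q>0$, the product shows that $\mathsf b$ is holomorphic on $q^2\le|z|\le1$, and that $\mathsf b(z)\mathsf b(1/z)=\mathsf b(z)\mathsf b(q^2z)=1$. So $|\mathsf b|=1$ on both boundary circles. By the maximum principle and Hopf's lemma, $|\mathsf b|<1$ inside and $\partial_\theta\arg\mathsf b(e^{i\theta})>0$. For $q=0$ we have $\mathsf b=z$. By compactness, property 2 holds for all such $\epsilon$.

By the argument principle, $1-\mathfrak a$ has $2N+2$ zeros in $r<|z|<r^{-1}$. They are $\pm1$ and the points $z_j^{\pm1}=e^{\pm i\theta_j}$ defined by $\Xi(\theta_j)=2\pi j$, $1\le j\le N$. Build $P$ from these zeros.

The function $(1-\mathfrak a)/(PY)$ is zero-free on the annulus, has winding number zero, and is invariant under $z\to1/z$. Its logarithm $h=\sum_mh_mz^m$ therefore satisfies $h_m=h_{-m}$.

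Let $\gamma_m$ be the Laurent coefficients of $\log(1-\mathfrak a)$ on $|z|=r$, so that $|\gamma_m|\le Cr^{-m}e^{-cN}$ for $m\in\mathbb Z$. On that circle, $\log P$ and $\log Y$ contain only positive powers. Hence $h_m=\gamma_{-m}$ for $m\ge0$, which gives property 3. Comparing the positive powers gives
$$\sum_j(z_j^m+z_j^{-m})+\chi_m-y_m=m(\gamma_{-m}-\gamma_m).$$
By (3.8), the $p_m$ we started from are the power sums of these zeros if and only if
$$\epsilon_m=\frac{m(\gamma_{-m}-\gamma_m)}{1+q^{2m}},\qquad m\ge1.$$
As a function of $\epsilon$ in the unit ball, the right-hand side has norm and Lipschitz constant at most $Ce^{-cN}$, and it is continuous in $(q,w)$. Its fixed point gives the required solution and property 1. ∎

For $q>0$ this solution is admissible.

## 4 Overlap and norm in the finite chain

### 4.1 The overlap with the dimer state

Let $g(z)=1/\big(X(qz)-X(w)\big)=qz/\phi(qz)$, and define
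$$\mathcal J=\frac{\det_{1\le j,k\le N}\big[g(z_j)^k-g(1/z_j)^k\big]}{\Delta_{\mathbf z}\prod_j(z_j-z_j^{-1})}.\tag{4.1}$$

**Proposition 4.1.** *For any $\mathbf z$, with $c_0=\dfrac{q^2w^2-1}{q^{1/2}w(1-q^2)}$,*
$$\langle D,\Psi(\mathbf z|\mathbf w_\circ)\rangle=c_0^N\,q^{N(N-1)}\,\mathcal J^2\prod_j\big(g(z_j)g(1/z_j)\big)^{-N}.\tag{4.2}$$

*Proof.* We use the following identity of [22], where the pairs $(\xi_j,\eta_j)$ are permuted together:
$$\sum_{\pi\in\mathfrak S_N}\operatorname{sgn}\pi\prod_{i<j}(\xi_{\pi(j)}-\eta_{\pi(i)})=\det_{1\le j,k\le N}\left[\frac{\xi_j^k-\eta_j^k}{\xi_j-\eta_j}\right].\tag{4.3}$$
To see it, use column operations to replace $t^N$ in the last column by $\prod_i(t-\eta_i)$. That column becomes $\prod_{i\ne j}(\xi_j-\eta_i)$, and expanding along it gives (4.3) by induction.

Now let $\xi_j=g(1/z_j)$ and $\eta_j=g(z_j)$. Each dimer contains exactly one particle, and
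$$q^{-1/2}\varphi_{2j-1}(z_j)+q^{1/2}\varphi_{2j}(z_j)=(q-q^{-1})\,c_0\,\xi_j^{\,j}\eta_j^{\,1-j}.$$
The two factors of (3.1) are
$$\frac{z_j-q^2z_i}{z_j-z_i}=\frac{-q\,(\xi_j-\eta_i)}{\xi_j\eta_i(X_j-X_i)},\qquad\frac{z_iz_j-q^2}{z_iz_j-1}=\frac{-q\,(\xi_j-\xi_i)}{\xi_i\xi_j(X_j-X_i)}.$$
So the term $\tilde{\mathbf z}=\mathbf z$ of the overlap equals
$$(q-q^{-1})^Nc_0^N\,q^{N(N-1)}\ \frac{\prod_{i<j}(\xi_j-\eta_i)}{\Delta_{\mathbf z}^2}\ \Delta(\xi)\prod_j\frac{\xi_j\,(\xi_j\eta_j)^{1-N}}{z_j-z_j^{-1}}.$$

The bulk sum over permutations is given by (4.3). Its result is invariant under each inversion $z_j\to z_j^{-1}$, which exchanges $\xi_j$ and $\eta_j$. It therefore factors out of the boundary sum over signs. That sum turns $\Delta(\xi)\prod_j\xi_j$ into $\det[\xi_j^k-\eta_j^k]$. Since $\xi_j-\eta_j=(q-q^{-1})(z_j-z_j^{-1})\xi_j\eta_j$, we obtain (4.2). ∎

### 4.2 The norm

The Gaudin matrix is $G_{jk}=z_k\partial_{z_k}\log\big[\kappa_j(z_j^{-1})/\kappa_j(z_j)\big]$.

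**Proposition 4.2.** *For an admissible solution of (3.3) with $\det G\ne0$,*
$$\langle\Psi(\mathbf z|\mathbf w^{-1}),\Psi(\mathbf z|\mathbf w)\rangle=\frac{\prod_{i<j}(1-q^2z_i^{\pm1}z_j^{\pm1})}{(1-q^2)^n\,\Delta_{\mathbf z}^2\prod_j(4-X_j^2)}\ \det G.\tag{4.4}$$

The proof is given in the appendix. For the roots of Proposition 3.2, differentiating (3.6) gives
$$G_{jk}=\Xi'(\theta_j)\,\delta_{jk}+K(\theta_j,\theta_k),\qquad K(\theta,\theta')=4\sum_{m\ge1}q^{2m}\sin m\theta\,\sin m\theta'.\tag{4.5}$$
This matrix is positive definite. So (4.4) applies and shows that the Bethe state is non-zero.

### 4.3 Identification of the leading eigenstate

**Proposition 4.3.** *For large $N$, the roots of Proposition 3.2 satisfy $\Lambda_{\mathbf z}=\Lambda$. Thus $\Psi(\mathbf z|\mathbf w_\circ)$ is a Perron eigenvector of $T$.*

*Proof.* Follow the path which first lowers $w$ to $1$ and then lowers $q$ to $0$. Both $H=q(T-1)/x$ and $E=q(\Lambda_{\mathbf z}-1)/x$ extend continuously along it. At $w=1$,
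$$H=q\sum_le_l,\qquad E=\sum_j\frac{(1-q^2)^2}{1+q^2-qX_j}.$$
For $q>0$ and $w>1$, the number $E$ is an eigenvalue of $H$ by Propositions 3.1 and 4.2. By continuity, it is one along the whole path.

For $q>0$, the eigenvalue of $H$ with largest real part is simple, by the Perron–Frobenius theorem. At $q=0$, $H$ counts the patterns $10$. Its largest eigenvalue is then $N$, it is simple, and $E=N$.

The set of points of the path where $E$ is the leading eigenvalue is thus non-empty and closed. It is also open, because that eigenvalue is simple. ∎

## 5 Corner free energy

### 5.1 The determinants in the thermodynamic limit

We use the roots of Proposition 3.2, with $(q_0,w_0)=(q,w)$. Write $\Xi_j'=\Xi'(\theta_j)$ and $\mathcal K=\prod_{m\ge1}(1+q^{2m})$.

Let $f$ be holomorphic on $\rho\le|z|\le\rho^{-1}$, with $f(1/z)=f(z)$ and $f(\pm1)=0$. Integrate $f\mathfrak a/\big(z(\mathfrak a-1)\big)$ over the boundary of this annulus. The residue theorem gives
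$$\sum_j\frac{f(z_j)}{\Xi'_j}=\frac1{2\pi}\int_0^\pi f(e^{i\theta})\,d\theta+O\Big(\max_{|z|=\rho}|f\mathfrak a|\Big).\tag{5.1}$$

**Proposition 5.1.** *The matrix $\mathsf G_{jk}=G_{jk}/\Xi_k'$ satisfies $\|\mathsf G^{-1}\|\le C$ and $\det\mathsf G=\mathcal K+O(e^{-cN})$.*

*Proof.* The first bound follows from $K\ge0$ and $cN\le\Xi'\le CN$. By (4.5), $\det\mathsf G$ is the determinant on $\ell^2(\mathbb N)$ of
$$\delta_{ml}+4q^{m+l}\sum_j\frac{\sin m\theta_j\,\sin l\theta_j}{\Xi_j'}=(1+q^{2m})\,\delta_{ml}+O\big((q/\rho)^{m+l}e^{-cN}\big),$$
where we used (5.1). The error is $O(e^{-cN})$ in trace norm. ∎

Let $\Theta(z)=\prod_{l\ge0}\phi(q^{2l+1}z)\,\phi(q^{2l+1}/z)$.

**Proposition 5.2.** *There are non-zero constants $c_1,c_2$, depending only on $q,w$, such that*
$$\mathcal J=\big(\mathcal K+O(e^{-cN})\big)\,c_1^N\,c_2^{N(N-1)/2}\prod_j\frac{(q^4z_j^{\pm2};q^4)_\infty}{\Theta(z_j)^N}\prod_{i<j}(q^2z_i^{\pm1}z_j^{\pm1};q^2)_\infty.\tag{5.2}$$

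*Proof.* We compare (4.1) with a determinant of elliptic functions. Define
$$F_k(z)=\sum_{l\in\mathbb Z}(-1)^l\,g(q^{2l}z)^k .$$
Since $g(q^{-2}z^{-1})=g(z)$, we have $F_k(q^2z)=F_k(1/z)=-F_k(z)$. If $g^k=\sum_{m\ge1}g_mz^m$, then near the unit circle
$$F_k(z)=\sum_{m\ge1}\frac{g_m}{1+q^{2m}}\,(z^m-z^{-m}).$$
Therefore
$$g(z)^k-g(1/z)^k=F_k(z)+\widehat KF_k(z),\qquad\widehat KF(e^{i\theta})=\frac1{2\pi}\int_0^\pi K(\theta,\theta')F(e^{i\theta'})\,d\theta'.\tag{5.3}$$

Modulo $q^{2\mathbb Z}$, the function $F_k$ has exactly two poles, of order $k$, at $(qw)^{\pm1}$, and it vanishes at $\pm1$. Let $\mathcal X(z)=\mathcal X(q^2z)=\mathcal X(1/z)$ have simple poles at $(qw)^{\pm1}$ only, with $\mathcal X/g\to1$ at $z=1/(qw)$. Comparing zeros and poles gives
$$F_1(z)=c_1\frac{(z-z^{-1})\,(q^4z^{\pm2};q^4)_\infty}{\Theta(z)},\qquad\mathcal X(z)-\mathcal X(y)=c_2\frac{\big(X(z)-X(y)\big)\,(q^2z^{\pm1}y^{\pm1};q^2)_\infty}{\Theta(z)\,\Theta(y)}.\tag{5.4}$$
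The ratio $F_k/F_1$ is then a monic polynomial of degree $k-1$ in $\mathcal X$. Hence
$$\det[F_k(z_j)]=\prod_jF_1(z_j)\prod_{i<j}\big(\mathcal X(z_j)-\mathcal X(z_i)\big).$$
After division by the denominator of (4.1), this is the right-hand side of (5.2) without its first factor.

Let $\ell_j$ be the combination of $F_1,\dots,F_N$ with $\ell_j(z_i)=\delta_{ij}$. By (5.3), it remains to prove
$$\det\big[\delta_{ij}+\widehat K\ell_j(z_i)\big]=\mathcal K+O(e^{-cN}).\tag{5.5}$$
We have
$$\ell_j(z)=\frac{R(z)}{\mathcal X(z)-\mathcal X(z_j)}\,\frac{\mathcal X'(z_j)}{R'(z_j)},\qquad R(z)=F_1(z)\prod_i\big(\mathcal X(z)-\mathcal X(z_i)\big).$$
By (5.4) and property 3 of Proposition 3.2, $R$ equals, up to a factor independent of $z$,
$$\big(\mathfrak a^{-1/2}-\mathfrak a^{1/2}\big)\;\frac{e^{-h(z)}\,(q^4z^{\pm2};q^4)_\infty\prod_i(q^2z^{\pm1}z_i^{\pm1};q^2)_\infty}{\big(Y(z)Y(1/z)\big)^{1/2}\,\Theta(z)^{N+1}} .$$
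In the logarithm of the fraction, the coefficient of $N(z^m+z^{-m})/m$ is
$$-\frac{A_m}2-\frac{q^{2m}A_m}{1-q^{2m}}+\frac{q^mW_m}{1-q^{2m}}=0 .$$
So the fraction is bounded above and below on $\rho\le|z|\le\rho^{-1}$, uniformly in $N$.

The derivative of $\mathfrak a^{-1/2}-\mathfrak a^{1/2}$ at $z_j$ has modulus $\Xi_j'\ge cN$. Moreover, (5.4) gives $|\mathcal X(z)-\mathcal X(z_j)|\ge c$ on $|z|=\rho$. It follows that $|\ell_j|\le C|\mathfrak a|^{-1/2}$ on this circle.

Apply (5.1) to $f=K(\theta_i,\cdot)\,\ell_j$. The error is $O(\max|\mathfrak a|^{1/2})$, so that
$$\delta_{ij}+\widehat K\ell_j(z_i)=\mathsf G_{ij}+O(e^{-cN}).$$
Proposition 5.1 now gives (5.5). ∎

### 5.2 Expression of the free energies

**Theorem 5.1.** *For every $Q>4$ and $x>0$, as $M,N\to\infty$,*
$$\log Z_{M,N}=MNf_b+Mf_s(w)+Nf_s(w^*)+f_c+O\big(Me^{-cN}+Ne^{-cM}\big),\tag{5.6}$$
*where*
$$f_b=\log\frac{\sqrt Q\,w^2}{x}+2\sum_{k\ge1}\frac{q^{2k}(w^{2k}-w^{-2k})}{k(1+q^{2k})},\qquad f_s(w)=-\sum_{k\ge1}\frac{q^{2k}(1-q^{2k})(w^{2k}-w^{-2k})}{k(1+q^{4k})},$$
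$$f_c=\sum_{k\ge1}\frac{q^{2k}+4q^{4k}+q^{6k}}{k(1-q^{8k})}.\tag{5.7}$$
*In particular, $f_c$ is independent of $x$ and satisfies the Vernier–Jacobsen formula (1.2).*

*Proof.* By (3.5) and Proposition 4.3,
$$\log\Lambda=2N\log w+\sum_{m\ge1}\frac{q^m(w^m-w^{-m})}m\,p_m .$$
By Proposition 3.2, the coefficient of $M$ in (2.4) is therefore $Nf_b+f_s(w)+O(e^{-cN})$.

For the second term of (2.4), write $\operatorname{ct}[a_N]=\alpha_0$ when
$$\log|a_N|=\alpha_2N^2+\alpha_1N+\alpha_0+O(e^{-cN}).$$
By Proposition 3.2, a sum $\sum_m(u_mp_m+u_m'p_m^2)$ with $u_m=O((qw)^m)$ and $u_m'=O(q^{2m})$ has such an expansion. Its constant term is obtained by replacing $p_m$ with $B_m$. A term $N\sum_mu_mp_m$ has constant term zero. Thus the $N$-th powers in (4.2) and (5.2), and the powers of $q,c_0,c_1,c_2$, do not contribute.

The number $B_m$ vanishes for odd $m$. In the sums over $k$ below, we abbreviate
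$$s=q^{2k},\qquad b=B_{2k}=-\frac{2(1-s)}{1+s^2}.$$
We also use
$$\sum_{i<j}X(z_i^m)X(z_j^m)=\tfrac12\,(p_m^2-p_{2m}-2N).$$

*The overlap.* The logarithms of the two remaining products in (5.2) are
$$-\sum_{k\ge1}\frac{q^{4k}\,p_{2k}}{k(1-q^{4k})}\qquad\text{and}\qquad-\sum_{m\ge1}\frac{q^{2m}(p_m^2-p_{2m}-2N)}{2m(1-q^{2m})}.$$
By (4.2), we get
$$\operatorname{ct}\big[\langle D,\Psi\rangle^2\big]=4\operatorname{ct}[\mathcal J]=4\log\mathcal K+\sum_{k\ge1}\frac1k\left[\frac{2sb}{1-s}-\frac{s^2(4b+b^2)}{1-s^2}\right].\tag{5.8}$$

*The norm.* Differentiating property 3 of Proposition 3.2 at $z_j$ gives
$$\Xi_j'=(4-X_j^2)\,\big|Y(z_j)e^{h(z_j)}\big|\prod_{i\ne j}|X_j-X_i| .$$
The denominators $\Delta_{\mathbf z}^2\prod_j(4-X_j^2)$ of (4.4) therefore cancel. With Proposition 5.1,
$$\langle T_o\Psi,\Psi\rangle=\frac{\mathcal K+O(e^{-cN})}{(1-q^2)^N}\,\exp\sum_{m\ge1}\frac{y_mp_m-q^{2m}(p_m^2-p_{2m}-2N)}{2m}.$$
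Using (3.8), we obtain
$$\operatorname{ct}\big[\langle T_o\Psi,\Psi\rangle\big]=\log\mathcal K+\sum_{k\ge1}\frac1k\left[\frac{b(b+2)}4-\frac{s^2b^2}4+\frac{sb}2\right].\tag{5.9}$$

*The difference.* The bracket of (5.8) minus that of (5.9) equals
$$-\frac{(1+s^2)^2}{4(1-s^2)}\,b^2-\frac{(1-s)^2}{2(1+s)}\,b=-\frac{2s(1-s)^2}{1-s^4}.$$
Moreover $\log\mathcal K=\sum_k\frac{s}{k(1-s^2)}$. The constant term of the second logarithm in (2.4) is therefore
$$\sum_{k\ge1}\frac{3s(1+s^2)-2s(1-s)^2}{k(1-s^4)}=\sum_{k\ge1}\frac{s+4s^2+s^3}{k(1-s^4)}=f_c .$$

We have proved (5.6) with $Nf_s(w^*)$ replaced by some $\alpha_2N^2+\alpha_1N$. Apply this to both sides of (2.2), and let $N\to\infty$ with $N\le M\le2N$. The two polynomials in $M,N$ must coincide, so $\alpha_2=0$ and $\alpha_1=f_s(w^*)$. Finally, expanding $(1-q^{8k})^{-1}$ in (5.7) gives (1.2). ∎

**Remark.** As $Q\downarrow4$, formula (5.7) gives $f_c\sim\pi^2/(4\sqrt{Q-4})$. The correlation length $\xi$ of the isotropic model satisfies $\log\xi\sim\pi^2/\sqrt{Q-4}$ [8]. Hence $f_c\sim\frac14\log\xi$. This is the Cardy–Peschel term of a rectangle at central charge one, with the size replaced by $\xi$, and the asymptotics anticipated in [2] is now a theorem.

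## 6 Conclusion

We have proved the Vernier–Jacobsen formula for the corner free energy of the self-dual square lattice Potts model with $Q>4$, together with Baxter's anisotropic extension. The proof rests on the factorization (4.2). The bulk part and the boundary part of the Bethe state each produce the same determinant, and this determinant is asymptotically an elliptic product times the Fredholm determinant $\mathcal K$.

We have not treated the critical range $Q\le4$. The identities (4.2) and (4.4) are algebraic and remain valid there, but the estimates of Proposition 3.2 do not apply. The conjectures of [2] for other lattices and other boundary conditions are also outside the scope of this paper.

## Appendix A. Proof of the norm formula

Since $\det G\ne0$, the solution $\mathbf z$ persists under small changes of $\mathbf w$. By continuity, it is enough to prove (4.4) for generic $\mathbf w$.

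### A.1 Interpolation

For generic $\mathbf v=(v_1,\dots,v_L)$, put $u_k=X(v_k/q)$ and $\bar u_k=X(qv_k)$. Let $\mathcal C$ be the space of functions
$$\frac{\Pi\big(X(y_1),\dots,X(y_n)\big)}{\prod_{j,k}\big(X(y_j)-u_k\big)},$$
where $\Pi$ is a symmetric polynomial of degree less than $L$ in each variable, which vanishes whenever two arguments are $u_k$ and $\bar u_k$. For $I=\{k_1<\dots<k_n\}$, let $\operatorname{Res}_I$ be the iterated residue at $X(y_j)=u_{k_j}$.

The residue of $\tau(y|\mathbf v)/(y-y^{-1})$ at $y=q/v_k$, in the variable $X(y)$, is
$$\rho_k=\frac{1-q^2}q\prod_{l\ne k}\frac{u_k-\bar u_l}{X(v_l)-X(v_k)} .$$

**Lemma A.1.** *An element of $\mathcal C$ is determined by its residues $\operatorname{Res}_I$. The components of $\Psi(\mathbf y|\mathbf v)$ belong to $\mathcal C$. For $I=\{L-n+1,\dots,L\}$,*
$$\operatorname{Res}_I\Psi(\mathbf y|\mathbf v)=(-q^2)^{\binom n2}\,\frac{\Delta_{\mathbf v_I}}{\Delta(u_I)}\prod_{k\in I}\frac{\rho_k}{1-q^2}\ |0^{L-n}1^n\rangle.\tag{A.1}$$

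*Proof.* Suppose that $\Pi$ vanishes whenever $m$ arguments are distinct $u_k$. Fix $m-1$ arguments at distinct $u_k$. In a further variable, $\Pi$ vanishes at the $L-m+1$ other $u_k$ and at $m-1$ of the $\bar u_k$. It has $L$ zeros, so it is zero. Descending induction from $m=n$ proves the first claim.

The symmetrization in (3.2) removes the poles at $y_i=y_j^{\pm1}$ and at $y_j^2=1$. The remaining poles are simple and lie at $X(y_j)=u_k$. Each term tends to zero as $y_j\to0$ or $\infty$.

Only $\varphi_L$ has a pole at $y=q/v_L$, so
$$\operatorname*{Res}_{X(y_n)=u_L}\Psi(\mathbf y|\mathbf v)=\frac{\rho_L}{1-q^2}\prod_{i<n}q^2\,\frac{\bar u_L-X(y_i)}{u_L-X(y_i)}\ \Psi(y_1,\dots,y_{n-1}|v_1,\dots,v_{L-1})\otimes|1\rangle .$$
This gives the vanishing condition for $k=L$, and (3.4) extends it to every $k$. Iterating the formula gives (A.1). ∎

For $L=n$ we obtain Tsuchiya's formula
$$\Psi_{1\dots n}(\mathbf y|\mathbf v)=q^{n(n-2)}\,\mathcal I(\mathbf y|\mathbf v),\tag{A.2}$$
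$$\mathcal I(\mathbf y|\mathbf v)=\frac{\prod_{j,k}\big(X(y_j)-\bar u_k\big)}{\Delta_{\mathbf y}\,\Delta_{\mathbf v}}\,\det\left[\frac1{(X(y_j)-u_k)(X(y_j)-\bar u_k)}\right].$$
Indeed, $\mathcal I$ belongs to $\mathcal C$, and its only residue is $\prod_{j\ne k}(u_j-\bar u_k)/\big(\Delta(u)\Delta_{\mathbf v}\big)$. Multiplied by $q^{n(n-2)}$, this agrees with (A.1). Note that $\mathcal I$ is symmetric in $\mathbf v$ and invariant under $(q,\mathbf v)\to(q^{-1},\mathbf v^{-1})$.

### A.2 The scalar product

Let $\mathbf z$ solve (3.3), and take $\mathbf v=\mathbf w^{-1}$. Put $\kappa_j=\kappa_j(z_j)$ and
$$\mathcal P_{ij}=S(z_i,z_j)\,S(z_i,z_j^{-1})=\frac{(1-q^2z_i^{\pm1}z_j^{\pm1})}{(X_i-X_j)^2},\qquad\mathcal P=\prod_{i<j}\mathcal P_{ij}.$$

We first compute one component. A superscript $[1/q]$ indicates that $q$ is inverted. By the Bethe equations, every term of (3.2) satisfies
$$\prod_j\tau(\tilde z_j|\mathbf w)\prod_{i<j}S(\tilde z_i,\tilde z_j)=\frac{\prod_j\kappa_j}{\mathcal P}\prod_{i<j}q^4S^{[1/q]}(\tilde z_j,\tilde z_i).$$
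Also $\varphi_l(z)=-q^{-1}\tau(z|\mathbf w)\,\varphi^{[1/q]}_{L+1-l}(z)$, where the last function is taken with the inhomogeneities in reverse order. For $I=\{L-n+1,\dots,L\}$, formula (A.2) with $q$ inverted then gives
$$\Psi_{L-n+1,\dots,L}(\mathbf z|\mathbf w)=(-1)^nq^{n(n-1)}\,\frac{\prod_j\kappa_j}{\mathcal P}\,\mathcal I(\mathbf z|\mathbf v_I).\tag{A.3}$$

Define
$$E_j(y)=\tau(y|\mathbf v)\prod_{i\ne j}\big(X(y/q^2)-X_i\big),\qquad\Omega_j(y)=\frac{E_j(y)-E_j(1/y)}{(y-y^{-1})\,(X(y)-X_j)} .$$
We claim that
$$\langle\Psi(\mathbf y|\mathbf v),\Psi(\mathbf z|\mathbf w)\rangle=\frac{(-q^4)^{\binom n2}\prod_j\kappa_j}{(1-q^2)^n\,\mathcal P}\ \frac{\det[\Omega_j(y_k)]}{\Delta_{\mathbf z}\,\Delta_{\mathbf y}}.\tag{A.4}$$

The Bethe equations read $E_j(z_j)=E_j(z_j^{-1})$. So $\Omega_j$ is a rational function of $X(y)$, with only simple poles at the $u_k$, and it is $O(X(y)^{n-3})$ at infinity. Its residue at $u_k$ is
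$$\rho_k\,\frac{\prod_i(\bar u_k-X_i)}{(u_k-X_j)(\bar u_k-X_j)} .$$
Its value at $\bar u_k$ has the same dependence on $j$, because $\tau(1/(qv_k)|\mathbf v)=0$. Hence the right-hand side of (A.4) belongs to $\mathcal C$, and
$$\operatorname{Res}_I\frac{\det[\Omega_j(y_k)]}{\Delta_{\mathbf z}\Delta_{\mathbf y}}=(-1)^n\,\frac{\Delta_{\mathbf v_I}}{\Delta(u_I)}\prod_{k\in I}\rho_k\ \mathcal I(\mathbf z|\mathbf v_I).$$
By (A.1) and (A.3), the two sides of (A.4) have the same residue for $I=\{L-n+1,\dots,L\}$. Both sides are symmetric in $\mathbf w$, the left one by (3.4) and $\check R_l(a^{-1},b^{-1})=\check R_l(a,b)^{-1}$. So all residues agree, and Lemma A.1 proves (A.4).

Finally, let $\mathbf y\to\mathbf z$. L'Hôpital's rule for $j=k$, and the Bethe equations for $j\ne k$, give
$$\Omega_j(z_k)=-\frac{E_k(z_k)\,G_{kj}}{(z_k-z_k^{-1})(z_j-z_j^{-1})} .$$
Since $\tau(z|\mathbf v)\,\tau(z^{-1}|\mathbf w)=1$, we also have
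$$\kappa_k\,E_k(z_k)=\prod_{i\ne k}q^{-2}(X_k-X_i)\,\mathcal P_{ik}.$$
Substituting both identities in (A.4) gives $\mathcal P\det G\big/\big((1-q^2)^n\prod_j(4-X_j^2)\big)$, which is (4.4). ∎
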